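\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Expansion of power maps and polynomial shears]
{Expansion of power maps and polynomial shears modulo most primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the graph on $\F_p$ in which $x$ is joined to $x+1$ and to $x^D$. Assuming the Generalized Riemann Hypothesis, we prove that for every $D\geq2$ these graphs form a family of expanders once a set of primes of arbitrarily small density is discarded. We prove the same for the Schreier graphs of any two nonlinear shears $(x+P(y),y)$ and $(x,y+Q(x))$ of the plane. It follows that the Chung--Diaconis--Graham process, with the doubling map replaced by the cube, mixes in $O(\log p)$ steps for all but an arbitrarily small proportion of the primes $p\equiv2\pmod 3$. The proof compares the spectra at primes of different sizes by counting points on zero-dimensional varieties.
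\end{abstract}
\maketitle

\section{Introduction and statement of the results}
Let $p$ be a prime and let $D\geq 2$ be an integer. We denote by $\Gamma_p(D)$ the multigraph with vertex set $\F_p$ and edges
\begin{equation*}
\{x,x+1\}\quad\text{and}\quad\{x,x^D\}\qquad(x\in\F_p).
\end{equation*}
Its degrees are at most $D+3$. The spectral gap of a finite multigraph $\Gamma$ is
\begin{equation*}
\gamma(\Gamma)=\min_{\psi}\frac{\sum_{\text{edges }\{x,y\}}|\psi(x)-\psi(y)|^2}{\sum_x|\psi(x)|^2},
\end{equation*}
where $\psi$ runs over the nonzero real functions of mean zero on the vertices. Graphs of bounded degree form a family of expanders if their spectral gaps are bounded away from zero.

These graphs are closely related to the Markov chain
\begin{equation}\label{chain}
Y_{n+1}=f(Y_n)+\varepsilon_{n+1}
\end{equation}
on $\F_p$, where $f$ is a bijection and the $\varepsilon_n$ are independent and uniform on $\{-1,0,1\}$. Its mixing time is the least $n$ such that, for every starting point, $Y_n$ is within $1/4$ of the uniform distribution in total variation. Since $Y_n$ takes at most $3^n$ values, the mixing time is at least $\log_3p-1$.

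For $f(x)=2x$, Chung, Diaconis and Graham \cite{CDG} proved the bound $O(\log p\log\log p)$; see \cite{BV2,EV} for later work on the linear case. Chatterjee and Diaconis \cite{CD} showed that the mixing time is $O(\log p)$ under an expansion condition which almost all bijections satisfy, and they asked for explicit examples. He, Pham and Xu \cite{HPX} treated $f(x)=1/x$. In that case the maps lie in $\mathrm{PGL}_2(\F_p)$, where expansion is known from the work of Selberg (see \cite{Lu}) and of Bourgain and Gamburd \cite{BG}. Their methods do not apply to nonlinear polynomials, of which the simplest is $x^3$ for $p\equiv 2\pmod 3$. For chains of this type the best published bound that we know is $O(p^{1+\epsilon})$, due to He \cite{He}. One expects the following.

\begin{conjecture}\label{conj}
For every $D\geq 2$, the graphs $\Gamma_p(D)$ form a family of expanders. If $\gcd(D,p-1)=1$, the chain \eqref{chain} with $f(x)=x^D$ has mixing time $O_D(\log p)$.
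\end{conjecture}

There is a similar problem in the plane. Let $P,Q\in\Z[t]$ be nonconstant, and put
\begin{equation}\label{shears}
a(x,y)=(x+P(y),y),\qquad b(x,y)=(x,y+Q(x)).
\end{equation}
Let $\Omega_p$ be obtained from $\F_p^2$ by removing the common fixed points, which are given by $Q(x)=P(y)=0$. Let $\Gamma_p(P,Q)$ be the multigraph on $\Omega_p$ with edges $\{\omega,a\omega\}$ and $\{\omega,b\omega\}$. For $P(t)=Q(t)=t$ these graphs are expanders by Selberg's theorem. In dimension at least three, Caprace and Kassabov \cite{CK} obtained expanders from nonlinear polynomial automorphisms by means of property (T). This is not available for \eqref{shears} when both degrees are at least two, because $a$ and $b$ then generate a free group; see \cite{FM}.

In this paper we treat both problems for most primes, assuming the Riemann Hypothesis for Dedekind zeta functions (GRH). Closed walks in the two graphs lead to two systems of equations. Let $k\geq1$ and $h=(u_1,v_1,\dots,u_k,v_k)$. For $D\geq3$ we consider
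\begin{equation}\tag{I}\label{I}
x_i^D=(x_{i-1}+u_i)^D+v_i\qquad(i\in\Z/k\Z),
\end{equation}
and for $\deg P,\deg Q\geq2$ we consider
\begin{equation}\tag{II}\label{II}
x_i=x_{i-1}+u_iP(y_{i-1}),\qquad y_i=y_{i-1}+v_iQ(x_i)\qquad(i\in\Z/k\Z).
\end{equation}
Unless stated otherwise, the positive constants $C,c,p_0$ and all implied constants depend only on $D$, or only on $P$ and $Q$. The values of $C$ and $c$ may change from line to line. We take $p_0$ larger than $D$, or than the absolute values of the leading coefficients of $P$ and $Q$.

We need three facts about these systems. The first is of a kind that goes back to White's proof \cite{Wh} that a translation and an odd prime power generate a free group; see also \cite{Co,CG}. We include a short proof of the form that we use.

\begin{theorem}\label{tower}
Let $D\geq3$, let $F$ be an algebraically closed field in which $D\neq0$, and let $u_i,v_i\in F^\times$. Suppose that $x_0$ is transcendental over $F$ and that $x_i^D=(x_{i-1}+u_i)^D+v_i$ for $1\leq i\leq k$. Then $x_k$ has degree $D$ over $F(x_0,\dots,x_{k-1})$.
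\end{theorem}

For an integer $L\geq2$, let $\nu$ be the law of the difference of two independent uniform elements of $\{1,\dots,L\}$. In the next two theorems the entries of $h$ are independent with law $\nu$, and ``the system'' means either \eqref{I} or \eqref{II}.

\begin{theorem}\label{degenerate}
For every prime $p\geq p_0$, the probability that the system has infinitely many solutions over $\overline{\F}_p$ is at most $C^k(1/L+1/p)^k$.
\end{theorem}

Let $N_k(p)$ be the expected number of solutions of the system in $\F_p$. For a function $g$ on the primes we write
\begin{equation*}
\E_X\,g(p)=\frac1X\sum_{X<p\leq2X}g(p)\log p.
\end{equation*}

\begin{theorem}\label{average}
Assume GRH. There are real numbers $\alpha_k$, depending on $L$ but not on $X$, such that for all $k\geq1$ and $X\geq p_0$,
\begin{equation*}
|\E_X\,N_k(p)-\alpha_k|\leq C^k\left(\frac{(\log L)^{10}}{X^{1/3}}+X^2\Big(\frac1L+\frac1X\Big)^k\right).
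\end{equation*}
\end{theorem}

From Theorem \ref{average} we deduce our two main results. Densities are taken relative to the set of all primes.

\begin{theorem}\label{main-power}
Assume GRH, and let $D\geq2$. For every $\gamma>0$, the primes $p$ with $\gamma(\Gamma_p(D))<\gamma$ have upper density at most $C\gamma^c$.
\end{theorem}

\begin{theorem}\label{main-plane}
Assume GRH, and let $P,Q\in\Z[t]$ have degrees at least two. For every $\gamma>0$, the primes $p$ with $\gamma(\Gamma_p(P,Q))<\gamma$ have upper density at most $C\gamma^c$.
\end{theorem}

Thus, for every $\epsilon>0$, each of these families is a family of expanders along a set of primes of lower density at least $1-\epsilon$. The proof of Theorem \ref{main-power} also gives the order of the mixing time.

\begin{theorem}\label{mixing}
Assume GRH, and let $D\geq3$ be odd. For every $\Lambda\geq1$, the primes $p$ such that $\gcd(D,p-1)=1$ and the chain \eqref{chain} with $f(x)=x^D$ has mixing time greater than $\Lambda\log p$ have upper density at most $C\Lambda^{-c}$.
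\end{theorem}

For odd $D$ the primes with $\gcd(D,p-1)=1$ have positive density. Hence, under GRH, both parts of Conjecture \ref{conj} hold outside an arbitrarily small proportion of the relevant primes. We do not prove the conjecture in full: our results are conditional, and the constants depend on the proportion that is discarded.

The use of the prime ideal theorem under GRH to relate random walks modulo many primes to varieties over $\Q$ is due to Breuillard and Varj\'u \cite{BV1,BV2}. Here $\alpha_k$ is an average number of irreducible components over $\Q$. We never estimate it, and use only that it does not depend on $X$. This implies that the average number of large eigenvalues of a suitable operator is almost the same for primes of size $X$ and primes of size $X^2$. The errors are summable over all scales, so the problem reduces to primes of size $\sqrt L$, where it is easy. As in the polynomial method of \cite{CGTV}, we count eigenvalues with bounded test polynomials rather than with powers.

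\section{Proof of Theorems \ref{tower}, \ref{degenerate}, and \ref{average}}
We use two facts from Kummer theory. Suppose that a field $K$ contains a primitive $D$-th root of unity, and that $y^D\in K^\times$. Then $[K(y):K]=D$ if and only if $y^D\notin K^{\times\ell}$ for every prime $\ell\mid D$. In that case, an element of $K^\times$ which is an $\ell$-th power in $K(y)$ lies in $(y^D)^jK^{\times\ell}$ for some $j$.

\begin{proof}[Proof of Theorem \ref{tower}]
By a \emph{chain of length $k$} we mean a sequence $x_0,y_0,\dots,x_k,y_k$ of elements transcendental over $F$ such that
\begin{equation*}
y_i-x_i\in F^\times\quad(0\leq i\leq k),\qquad v_i:=x_i^D-y_{i-1}^D\in F^\times\quad(1\leq i\leq k).
\end{equation*}
The data in the theorem give a chain with $y_{i-1}=x_{i-1}+u_i$ and $y_k=x_k+1$. A chain read backwards is again a chain. Put $K_{i,j}=F(x_i,\dots,x_j)$. We prove the following for all chains of length $k\geq1$ and all primes $\ell\mid D$.
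\begin{itemize}
\item[$(\mathrm a_k)$] $[K_{0,k}:K_{0,k-1}]=D$.
\item[$(\mathrm b_k)$] An element of $F(x_k)^\times$ which is an $\ell$-th power in $K_{0,k}$ lies in $(x_k^D-v_k)^jF(x_k)^{\times\ell}$ for some $j$.
\item[$(\mathrm c_k)$] If $u,v\in F^\times$, then $(x_k+u)^D+v\notin K_{0,k-1}^\times K_{0,k}^{\times\ell}$.
\end{itemize}
The polynomial $y_0^D+v_1$ has simple zeros, which gives $(\mathrm a_1)$. By reversal, $K_{0,1}=F(x_1)(y_0)$ has degree $D$ over $F(x_1)$. Since $y_0^D=x_1^D-v_1$, we obtain $(\mathrm b_1)$.

Assume $(\mathrm a_k)$ and $(\mathrm b_k)$, and suppose that $(\mathrm c_k)$ fails for $g(x)=(x+u)^D+v$. Let $\zeta$ be a primitive $D$-th root of unity. By $(\mathrm a_k)$, there is an automorphism of $K_{0,k}$ over $K_{0,k-1}$ which sends $x_k$ to $\zeta x_k$. Hence $g(\zeta x_k)/g(x_k)$ is an $\ell$-th power in $K_{0,k}$. Let $e(\beta)\in\{0,1\}$ be the order of $g$ at $\beta\in F$, and let $O=\{\beta:\beta^D=v_k\}$. By $(\mathrm b_k)$, there is an integer $j$ with
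\begin{equation*}
e(\zeta\beta)-e(\beta)\equiv j\cdot\mathbf 1_O(\beta)\pmod\ell\qquad(\beta\in F).
\end{equation*}
So $e$ is constant on each $\langle\zeta\rangle$-orbit other than $O$. If $\ell\nmid j$, then $e$ alternates along $O$. In this case $D$ is even, and counting the $D$ zeros of $g$ gives $D/2+e(0)\equiv0\pmod D$, which is impossible for $D\geq4$. Hence $\ell\mid j$, and the set of zeros of $g$ is stable under multiplication by $\zeta$. The sum of the zeros therefore vanishes. But this sum is $-Du\neq0$. This proves $(\mathrm c_k)$.

Now take a chain of length $k+1$. By $(\mathrm c_k)$, the element $x_{k+1}^D=y_k^D+v_{k+1}$ is not an $\ell$-th power in $K_{0,k}$. This gives $(\mathrm a_{k+1})$ for all chains. By reversal, $K_{0,k+1}=K_{1,k+1}(y_0)$ has degree $D$ over $K_{1,k+1}$.

Suppose that $g\in F(x_{k+1})^\times$ is an $\ell$-th power in $K_{0,k+1}$. Then $g=(y_0^D)^js^\ell$ with $s\in K_{1,k+1}^\times$. We have $y_0^D=(y_1+u)^D-v_1$ with $u=x_1-y_1\in F^\times$. Applying $(\mathrm c_k)$ to the chain $y_{k+1},x_{k+1},\dots,y_1,x_1$, we get
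\begin{equation*}
y_0^D\notin K_{2,k+1}^\times K_{1,k+1}^{\times\ell}.
\end{equation*}
As $g\in K_{2,k+1}^\times$, this forces $\ell\mid j$. So $g$ is an $\ell$-th power in $K_{1,k+1}$, and $(\mathrm b_k)$ for the chain $x_1,y_1,\dots,x_{k+1},y_{k+1}$ gives $(\mathrm b_{k+1})$. The induction is complete.
\end{proof}

Consider a system of $m$ equations with integer coefficients in unknowns $z_1,\dots,z_m$, in which each equation involves at most three unknowns. Let $N\geq\max(m,2)$. We say that the system has \emph{size at most $N$} if there are nonzero $R_1,\dots,R_m\in\Z[t]$ and an integer $1\leq M\leq e^N$ such that:
\begin{itemize}
\item the equations and the $R_i$ have degree at most $N$ and coefficients of absolute value at most $e^N$;
\item over any field in which $M\neq0$ there are at most $N$ solutions, and each of them satisfies $R_i(z_i)=0$ for all $i$.
\end{itemize}

\begin{lemma}\label{size}
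Let $H\geq2$, and let the entries of $h\in\Z^{2k}$ have absolute value at most $H$.
\begin{enumerate}
\item[(i)] Either \eqref{I} has infinitely many solutions over every algebraically closed field, or it has size at most $C^k\log H$.
\item[(ii)] If no entry of $h$ is zero, then \eqref{II} has size at most $C^k\log H$. One may take $M=|c_Pc_Q\prod_iu_iv_i|$, where $c_P$ and $c_Q$ are the leading coefficients of $P$ and $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Regard $x_0$ and $x_k$ as distinct unknowns. The quotient of $\Z[x_0,\dots,x_k]$ by the $k$ equations is then a free $\Z[x_0]$-module of rank $D^k$. Let $R(x_0)$ be the determinant of multiplication by $x_k-x_0$. Over an algebraically closed field, $R(t)=0$ if and only if \eqref{I} has a solution with $x_0=t$. If $R=0$, the first alternative holds.

For complex $t$, the number $R(t)$ is a product of $D^k$ factors $x_k-t$, where $x_0=t$ and $|x_i|\leq|x_{i-1}|+2H$. Therefore
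\begin{equation*}
|R(t)|\leq(2|t|+2kH)^{D^k}.
\end{equation*}
So $R$ has degree at most $D^k$, and its coefficients are bounded by $(2+2kH)^{D^k}$. Rotating the indices gives such a polynomial for each unknown. If none of them is zero, let $M$ be the absolute value of the product of their leading coefficients. Over a field in which $M\neq 0$ there are at most $D^{2k}$ solutions, and (i) follows.

(ii) Put $\Delta=\deg P\cdot\deg Q$. Replace each unknown $z$ by $z'=Mz$. Since both degrees are at least two, the rescaled system has integer coefficients and consists of one equation
\begin{equation*}
(z')^d=\text{terms of lower total degree}
\end{equation*}
for each unknown, with $d=\deg P$ or $d=\deg Q$. The leading monomials are pairwise coprime, so the quotient ring is a free $\Z$-module of rank $\Delta^k$. In particular, there are at most $\Delta^k$ solutions over any field in which $M\neq0$.

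Let $\chi$ be the characteristic polynomial of multiplication by $z'$ on this module, and put $R(t)=\chi(Mt)$. Every solution satisfies $R(z)=0$. If $z_0$ is a coordinate of largest modulus in a complex solution of \eqref{II}, then $|P(z_0)|\leq2|z_0|$ or $|Q(z_0)|\leq2|z_0|$, so that $|z_0|\leq C$. Hence the roots of $\chi$ have modulus at most $CM$, and the coefficients of $R$ are bounded by $(CM^2)^{\Delta^k}$. As $\log M\ll k\log H$, this proves (ii).
\end{proof}

We view $h$ as a cyclic sequence with entries in a field. Suppose that $k\geq2$ and that $h$ has three consecutive entries $s,0,t$. A \emph{contraction} replaces them by the single entry $s+\xi t$. Here $\xi$ is any $D$-th root of unity in case \eqref{I}, and $\xi=1$ in case \eqref{II}. We call $h$ \emph{collapsible} if some sequence of $k-1$ contractions leads to a pair with a zero entry.

The solutions of \eqref{II} correspond to the fixed points of $b^{v_k}a^{u_k}\cdots b^{v_1}a^{u_1}$. A contraction changes this map only by a conjugation, and so it preserves the number of solutions over any field.

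\begin{proof}[Proof of Theorem \ref{degenerate}]
We first show that if there are infinitely many solutions over $F=\overline{\F}_p$, then $h$ is collapsible over $F$.

In case \eqref{II}, a sequence which is not collapsible contracts to one whose entries lie in $\F_p^\times$. By Lemma \ref{size}(ii), applied to integer representatives, there are then only finitely many solutions.

In case \eqref{I}, there is a solution in an extension of $F$ with one coordinate, and hence every coordinate, transcendental over $F$. Since $x_k=x_0$, Theorem \ref{tower} shows that some entry of $h$ is zero. This settles the case $k=1$. Let $k\geq2$. If $u_{i+1}=0$, then
\begin{equation*}
x_{i+1}^D=(x_{i-1}+u_i)^D+(v_i+v_{i+1}).
\end{equation*}
If $v_i=0$, then $\xi x_i=x_{i-1}+u_i$ for a $D$-th root of unity $\xi$, and
\begin{equation*}
x_{i+1}^D=\big(x_{i-1}+(u_i+\xi u_{i+1})\big)^D+v_{i+1}.
\end{equation*}
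In either case, deleting $x_i$ leaves a transcendental solution for a contraction of $h$. The claim follows by induction.

It remains to bound the probability that $h=(h_1,\dots,h_{2k})$ is collapsible. At each stage, an entry has the form $\sum_{j\in J}\xi_jh_j$, where $J$ is a block of the original positions and the $\xi_j$ are roots of unity of the allowed kind. A contraction deletes a block with sum zero and merges its two neighbours. The $k-1$ deleted blocks and the two final blocks partition the $2k$ positions. The partition is non-crossing, because a block at the time of its deletion lies in an arc which meets no other surviving block. At least $k$ of the blocks have sum zero.

There are at most $16^k$ non-crossing partitions, $k+1$ choices for the remaining block, and at most $C^k$ choices for the $\xi_j$. Every residue class modulo $p$ has $\nu$-measure at most $1/L+1/p$. The $k$ equations involve disjoint sets of entries, so they hold simultaneously with probability at most $(1/L+1/p)^k$. The theorem follows.
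\end{proof}

For Theorem \ref{average} we recall two standard estimates.

\begin{lemma}\label{fields}
Let $K$ be a number field of degree $n$ and discriminant $d_K$.
\begin{enumerate}
\item[(i)] \cite[\S1.3]{Se} If $K$ is unramified outside a finite set $\Sigma$ of primes, then
\begin{equation*}
\log|d_K|\leq n\sum_{p\in\Sigma}\log p+n|\Sigma|\log n.
\end{equation*}
\item[(ii)] \cite{LO} Under GRH, for $x\geq2$ and with an absolute implied constant,
\begin{equation*}
\sum_{\mathrm N\mathfrak p\leq x}\log\mathrm N\mathfrak p=x+O\big(x^{1/2}\log x\,(\log|d_K|+n\log x)\big).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{lemma}\label{count}
Assume GRH. Let $\mathcal S$ be a system of size at most $N$, and let $r$ be the number of Galois orbits in $\mathcal S(\overline\Q)$. Then, for $X\geq2$ and with an absolute implied constant,
\begin{equation*}
\sum_{\substack{X<p\leq2X\\ p\nmid M}}\#\mathcal S(\F_p)\log p=rX+O(N^{10}X^{1/2}\log^2X).
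\end{equation*}
\end{lemma}

\begin{proof}
Let $Z_i\subset\overline\Q$ be the set of roots of $R_i$, and let $q$ be the product of the leading coefficients of the $R_i$. Consider the algebraic integers
\begin{equation*}
q(\beta-\beta')\quad(\beta,\beta'\in Z_i)\qquad\text{and}\qquad q^Ng(\boldsymbol\beta),
\end{equation*}
where $g=0$ is an equation of $\mathcal S$, and $\boldsymbol\beta$ runs over the product of the sets $Z_i$ for the unknowns occurring in $g$. This list has at most $2N^4$ members, each of modulus $\exp(O(N^3))$, and it is permuted by the Galois group. Let $W$ be $qM$ times the product of its nonzero members. Then $W$ is a nonzero rational integer, and $\log|W|\ll N^7$.

Let $p\nmid W$, and fix a prime of $\overline\Q$ above $p$. Reduction maps $Z_i$ bijectively onto the set of roots of $R_i$ in $\overline\F_p$. Moreover, a point of $\prod_iZ_i$ solves $\mathcal S$ if and only if its reduction does. Hence $\mathcal S(\overline\Q)\to\mathcal S(\overline\F_p)$ is a bijection. It commutes with the decomposition group, and so inertia acts trivially on $\mathcal S(\overline\Q)$.

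Let $K_1,\dots,K_r$ be the fields generated by representatives of the Galois orbits. We have shown that they are unramified at every $p\nmid W$, and that for such $p$ the number $\#\mathcal S(\F_p)$ is the total number of prime ideals of norm $p$ in $K_1,\dots,K_r$. Their degrees have sum at most $N$, and Lemma \ref{fields}(i) gives $\log|d_{K_j}|\ll N^9$. We now apply Lemma \ref{fields}(ii) to each $K_j$. The prime ideals of degree at least two contribute $O(NX^{1/2})$. The primes dividing $W$ contribute $O(N\log|W|)$ to either count. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{average}]
Fix $h$ with entries of absolute value at most $L$. Let $n_p(h)$ be the number of solutions in $\F_p$ if the system has finitely many solutions over $\overline\F_p$, and let $n_p(h)=0$ otherwise. By B\'ezout's theorem, $n_p(h)\leq C^k$. We claim that there is a number $r(h)$, independent of $X$, with
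\begin{equation}\label{oneword}
\E_X\,n_p(h)=r(h)+O\big(C^k(\log L)^{10}X^{-1/3}\big).
\end{equation}

In case \eqref{II}, we first contract $h$ over $\Z$ for as long as possible. If we reach a pair with a zero entry, there are infinitely many solutions over $\overline\F_p$ for every $p\geq p_0$. Otherwise we reach a sequence of nonzero integers of absolute value at most $2kL$. So in both cases Lemma \ref{size} leaves two possibilities. Either $n_p(h)=0$ for all $p\geq p_0$, and we put $r(h)=0$, or we have a system of size at most $C^k\log L$. For the latter, \eqref{oneword} follows from Lemma \ref{count}, since the primes dividing $M$ contribute at most $C^kX^{-1}\log M$.

Let $\alpha_k$ be the expectation of $r(h)$. For every $h$ the system has at most $C^kp^2$ solutions in $\F_p$. By Theorem \ref{degenerate}, $N_k(p)$ therefore differs from the expectation of $n_p(h)$ by at most $C^kp^2(1/L+1/p)^k$. Averaging \eqref{oneword} over $h$ gives the theorem.
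\end{proof}

\section{Proof of Theorem \ref{main-power} and Theorem \ref{main-plane}}
Both proofs rest on the following proposition, which carries a spectral gap from primes of size $\sqrt L$ to most larger primes.

\begin{proposition}\label{transport}
Assume GRH. Let $0<\delta\leq1$ and $C_0\geq1$. There are $c>0$ and $L_0$, depending only on $\delta$ and $C_0$, with the following property. Let $L\geq L_0$. For each prime $p>\sqrt L$, let $T_p$ be a real symmetric matrix of order at most $p^2$, with eigenvalues $1\geq\lambda_1(p)\geq\lambda_2(p)\geq\cdots\geq0$. Suppose that
\begin{enumerate}
\item[(a)] $\lambda_1(p)\geq\delta$ for all $p$;
\item[(b)] $\lambda_2(p)\leq C_0L^{-1/2}$ for $p\leq2\sqrt L$;
\item[(c)] there are real numbers $\mu_k$ such that, for all $k\geq1$ and $X\geq\sqrt L$,
\begin{equation*}
|\E_X\tr T_p^k-\mu_k|\leq C_0^k\left(\frac{(\log L)^{10}}{X^{1/3}}+X^2\Big(\frac1L+\frac1X\Big)^k\right).
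\end{equation*}
\end{enumerate}
Then the primes with $\lambda_2(p)\geq\delta/2$ have upper density at most $L^{-c}$.
\end{proposition}

\begin{proof}
In this proof the constants depend only on $\delta$ and $C_0$, and $L$ is large. Put $\kappa=1/(100\log(3C_0))$ and
\begin{equation*}
n_j=2^j\lceil\kappa\log L\rceil,\qquad\tau_0=\delta/8,\qquad\tau_{j+1}=\tau_j+n_j^{-1/4}\qquad(j\geq0).
\end{equation*}
Then $\delta/8\leq\tau_j\leq\delta/4$ for all $j$. Define
\begin{equation*}
\varphi_j(t)=\sum_{\tau_jn_j\leq s\leq n_j}\binom{n_j}{s}t^s(1-t)^{n_j-s}.
\end{equation*}
For $0\leq t\leq1$, this is the probability of at least $\tau_jn_j$ successes in $n_j$ independent trials with success probability $t$. Expanding the powers, we get
\begin{equation}\label{coefficients}
\varphi_j(t)=\sum_{\delta n_j/8\leq k\leq n_j}c_{j,k}t^k,\qquad\sum_k|c_{j,k}|\leq3^{n_j}.
\end{equation}
Hoeffding's inequality gives
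\begin{equation}\label{nearone}
1-e^{-\delta^2n_j/8}\leq\varphi_j(t)\leq1\qquad(\delta/2\leq t\leq1).
\end{equation}
We also have
\begin{equation}\label{monotone}
\varphi_{j+1}(t)\leq(1+n_j^{-1/2})\varphi_j(t)\qquad(0\leq t\leq1).
\end{equation}
To see this, condition on exactly $s\geq2\tau_{j+1}n_j$ successes in $2n_j$ trials. The number of successes in the first $n_j$ trials is then hypergeometric, with mean at least $\tau_jn_j+n_j^{3/4}$ and variance at most $n_j/4$. By Chebyshev's inequality it is at least $\tau_jn_j$ with probability at least $1-\frac14n_j^{-1/2}$. This implies \eqref{monotone}.

Now put
\begin{equation*}
\Phi_j(X)=\E_X\sum_{i\geq2}\varphi_j(\lambda_i(p)),\qquad\beta_j=\sum_kc_{j,k}\mu_k-1.
\end{equation*}
By (a) and \eqref{nearone}, the inner sum is $\tr\varphi_j(T_p)-1+O(e^{-\delta^2n_j/8})$. Lemma \ref{fields}(ii) for $K=\Q$ gives $\E_X1=1+O(X^{-1/3})$. Hence (c) and \eqref{coefficients} yield
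\begin{equation}\label{comparison}
\Phi_j(X)-\beta_j\ll(3C_0)^{n_j}\left(\frac{(\log L)^{10}}{X^{1/3}}+X^2\Big(\frac1L+\frac1X\Big)^{\delta n_j/8}\right)+e^{-\delta^2n_j/8}.
\end{equation}

Let $X_j=L^{\delta n_j/32}$ and $I_j=[X_j^{1/2},X_j]$. For $X\in I_j$ we have $X\geq L$, and
\begin{equation*}
X^{-1/3}\leq L^{-\delta n_j/192},\qquad X^2(2/L)^{\delta n_j/8}\leq2^{n_j}L^{-\delta n_j/16}.
\end{equation*}
Also $(\log L)^{10}\leq e^{n_j}$. Since $L$ is large, \eqref{comparison} becomes
\begin{equation}\label{window}
\Phi_j(X)=\beta_j+O(e^{-\delta^2n_j/8})\qquad(X\in I_j).
\end{equation}
Let $m_j=\sup_{X\in I_j}\Phi_j(X)$. The point $X_j$ lies in both $I_j$ and $I_{j+1}$. By \eqref{window} and \eqref{monotone},
\begin{align}
m_{j+1}&\leq\Phi_{j+1}(X_j)+O(e^{-\delta^2n_{j+1}/8})\notag\\
&\leq(1+n_j^{-1/2})m_j+O(e^{-\delta^2n_{j+1}/8}).\label{recursion}
\end{align}

To start the recursion we take $X=\sqrt L$. By (b) and \eqref{coefficients},
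\begin{equation*}
\Phi_0(\sqrt L)\ll L\cdot3^{n_0}(C_0L^{-1/2})^{\delta n_0/8}\ll L^{-1}.
\end{equation*}
As $(3C_0)^{n_0}\ll L^{1/100}$, the estimate \eqref{comparison} at $X=\sqrt L$ now gives
\begin{equation*}
\beta_0\ll L^{-1/7}+e^{-\delta^2n_0/8}\ll L^{-2c},\qquad\text{where }2c=\min(1/7,\kappa\delta^2/8).
\end{equation*}
Thus $m_0\ll L^{-2c}$ by \eqref{window}. The product $\prod_j(1+n_j^{-1/2})$ is bounded, and the error terms in \eqref{recursion} have sum $O(L^{-2c})$. It follows that $m_j\ll L^{-2c}$ uniformly in $j$.

Every large $X$ lies in some $I_j$, and then \eqref{nearone} gives
\begin{equation*}
\E_X\mathbf 1_{\lambda_2(p)\geq\delta/2}\leq2\Phi_j(X)\leq L^{-c}.
\end{equation*}
Summing over dyadic intervals, we obtain the proposition.
\end{proof}

Let $g$ be a permutation of a finite set with $g^p=1$. It acts on functions, which we equip with the $\ell^2$ norm. Put
\begin{equation*}
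A_g=\sum_{s\in\Z}\nu(s)g^s.
\end{equation*}
On the eigenspace of $g$ for a $p$-th root of unity $\zeta$, the operator $A_g$ is multiplication by $|L^{-1}\sum_{s=1}^L\zeta^s|^2$. Hence $0\leq A_g\leq1$, and
\begin{equation}\label{invariant}
\|A_g^{1/2}\psi-\psi\|\leq\|A_g\psi-\psi\|\leq L\|g\psi-\psi\|.
\end{equation}
For $\zeta\neq1$ we have $|\sum_{s=1}^L\zeta^s|\leq p/2$. So if $\Pi_g$ denotes the orthogonal projection onto the $g$-invariant functions, then
\begin{equation}\label{smallprime}
\|A_g^{1/2}-\Pi_g\|\leq L^{-1/2}\qquad(p\leq2\sqrt L).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main-power}]
Let $(U\psi)(x)=\psi(x^D)$ for functions $\psi$ on $\F_p$, so that $\|U\|\leq\sqrt D$. For $D=2$ we have $\|U^2\psi-\psi\|\leq(1+\sqrt2)\|U\psi-\psi\|$, and hence $\gamma(\Gamma_p(4))\leq6\gamma(\Gamma_p(2))$. We may therefore assume that $D\geq3$.

Let $g$ be the translation $x\mapsto x+1$, let $A=A_g$, and put
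\begin{equation*}
G=A^{1/2}UA^{1/2},\qquad T_p=D^{-1}GG^*.
\end{equation*}
The eigenvalues of $T_p$ lie in $[0,1]$. We check the hypotheses of Proposition \ref{transport} with $\delta=1/D$. Since $G$ fixes the constant functions, (a) holds. The projection $\Pi_g$ has rank one, so \eqref{smallprime} shows that $G$ is within $O(L^{-1/2})$ of an operator of rank one when $p\leq2\sqrt L$. This gives (b).

Let $\bar\nu$ be the reduction of $\nu$ modulo $p$. The matrices $A$ and $UAU^*$ have entries $\bar\nu(y-x)$ and $\bar\nu(y^D-x^D)$, respectively. Therefore
\begin{equation*}
\tr T_p^k=D^{-k}\tr\big((AUAU^*)^k\big)=D^{-k}N_k(p),
\end{equation*}
where $N_k(p)$ refers to \eqref{I}. Theorem \ref{average} now gives (c), with $C_0$ independent of $L$. Writing $\sigma_2(G)$ for the second largest singular value of $G$, we conclude that for every large $L$,
\begin{equation}\label{conclusion}
\text{the primes with }\sigma_2(G)\geq1/\sqrt2\text{ have upper density at most }L^{-c}.
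\end{equation}

We may assume that $\gamma$ is small. Put $L=\lfloor(4(\sqrt D+2)\sqrt\gamma)^{-1}\rfloor$, and suppose that $\gamma(\Gamma_p(D))<\gamma$. Then there is a unit vector $\psi$ of mean zero with $\|g\psi-\psi\|<\sqrt\gamma$ and $\|U\psi-\psi\|<\sqrt\gamma$. By \eqref{invariant},
\begin{equation*}
\|G\psi-\psi\|\leq(\sqrt D+1)\|A^{1/2}\psi-\psi\|+\|U\psi-\psi\|\leq\frac14.
\end{equation*}
Hence $\|G\phi\|\geq\frac34\|\phi\|$ for every $\phi$ in the plane spanned by $\psi$ and the constants. Thus $\sigma_2(G)\geq3/4>1/\sqrt2$, and the theorem follows from \eqref{conclusion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-plane}]
The maps $a$ and $b$ permute $\Omega_p$ and satisfy $a^p=b^p=1$. We apply Proposition \ref{transport} with $\delta=1$ and
\begin{equation*}
T_p=A_a^{1/2}A_bA_a^{1/2}.
\end{equation*}
The eigenvalues lie in $[0,1]$, and the constants give $\lambda_1(p)=1$. With $N_k(p)$ referring to \eqref{II}, we have
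\begin{equation*}
\tr T_p^k=\tr\big((A_bA_a)^k\big)=N_k(p)-\#\{(x,y)\in\F_p^2:Q(x)=P(y)=0\}.
\end{equation*}
So (c) follows from Theorem \ref{average} and from Lemma \ref{count} for the fixed system $Q(x)=P(y)=0$.

To check (b), let $\phi$ and $\psi$ be real unit vectors of mean zero which are invariant under $a$ and $b$, respectively. We split $\Omega_p$ into
\begin{equation*}
\Omega_1=\{Q(x)P(y)\neq0\},\quad\Omega_2=\{P(y)=0\},\quad\Omega_3=\{Q(x)=0\}.
\end{equation*}
The function $\phi$ is constant on each horizontal line with $P(y)\neq0$, and such a line has $O(1)$ of its $p$ points in $\Omega_3$. Hence $\|\phi\mathbf 1_{\Omega_3}\|\ll p^{-1/2}$. In the same way, $\|\psi\mathbf 1_{\Omega_2}\|\ll p^{-1/2}$. So $\Omega_2$ and $\Omega_3$ contribute $O(p^{-1/2})$ to $\langle\phi,\psi\rangle$. On the product set $\Omega_1$, the function $\phi$ depends only on $y$ and $\psi$ only on $x$. Therefore
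\begin{equation*}
\sum_{\Omega_1}\phi\psi=\frac1{|\Omega_1|}\Big(\sum_{\Omega_1}\phi\Big)\Big(\sum_{\Omega_1}\psi\Big)\ll\frac1p,
\end{equation*}
because both functions have mean zero and $|\Omega_2\cup\Omega_3|\ll p$. Thus $\Pi_b\Pi_a$ has norm $O(p^{-1/2})$ on the functions of mean zero. On the same space, $A_b^{1/2}A_a^{1/2}$ has norm $\lambda_2(p)^{1/2}$. By \eqref{smallprime}, for $\sqrt L<p\leq2\sqrt L$ we get
\begin{equation*}
\lambda_2(p)\ll(p^{-1/2}+L^{-1/2})^2\ll L^{-1/2},
\end{equation*}
which is (b).

Finally, let $\gamma$ be small and put $L=\lfloor(6\sqrt\gamma)^{-1}\rfloor$. If $\gamma(\Gamma_p(P,Q))<\gamma$, then by \eqref{invariant} there is a unit vector $\psi$ of mean zero with $\|T_p\psi-\psi\|\leq3L\sqrt\gamma\leq1/2$. Hence $\lambda_2(p)\geq1/2$. By Proposition \ref{transport}, such primes have upper density at most $L^{-c}$, as required.
\end{proof}

\section{Proof of Theorem \ref{mixing}}
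We keep the notation $g$, $U$, $A$, $G$ from the proof of Theorem \ref{main-power}. The theorem is a consequence of \eqref{conclusion}.

\begin{proof}[Proof of Theorem \ref{mixing}]
Let $L$ be large, and let $p$ be a prime with $\gcd(D,p-1)=1$ and $\sigma_2(G)<1/\sqrt2$. Then $U$ is unitary. So $G$ has norm one, fixes the constants and preserves the space of functions of mean zero. Its norm on that space is $\sigma_2(G)$.

The transition operator of the chain is $K=US$, where $S=(g^{-1}+1+g)/3$. On the $\zeta$-eigenspace of $g$, the operator $S$ is multiplication by $1-t/3$, where $t=|1-\zeta|^2\in[0,4]$. Since $1-(1-t/3)^2\geq2t/9$, every function $\phi$ satisfies
\begin{equation}\label{energy}
\|\phi\|^2-\|S\phi\|^2\geq\frac29\|g\phi-\phi\|^2.
\end{equation}
Let $\psi$ be a unit vector of mean zero. Put $\psi_1=S\psi$, $\psi_2=U\psi_1$ and
\begin{equation*}
\eta=1-\|K^2\psi\|^2=\big(\|\psi\|^2-\|S\psi\|^2\big)+\big(\|\psi_2\|^2-\|S\psi_2\|^2\big).
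\end{equation*}
As $S$ commutes with $g$ and has norm one, \eqref{energy} gives $\|g\psi_i-\psi_i\|\leq3\sqrt\eta$ for $i=1,2$. By \eqref{invariant},
\begin{equation*}
\|G\psi_1-\psi_2\|\leq\|A^{1/2}\psi_1-\psi_1\|+\|A^{1/2}\psi_2-\psi_2\|\leq6L\sqrt\eta.
\end{equation*}
On the other hand, $\|G\psi_1\|\leq\|\psi_1\|/\sqrt2$ and $\|\psi_2\|=\|\psi_1\|\geq\sqrt{1-\eta}$. Hence $\eta\gg L^{-2}$.

Thus $K^2$ has norm at most $1-cL^{-2}$ on the functions of mean zero. By the Cauchy--Schwarz inequality, for every starting point the law of $Y_{2n}$ is within $\sqrt p\,(1-cL^{-2})^n$ of the uniform distribution in total variation. The mixing time is therefore at most $C_1L^2\log p$, with $C_1$ absolute. For large $\Lambda$ we take $L=\lfloor\sqrt{\Lambda/C_1}\rfloor$ and apply \eqref{conclusion}. For bounded $\Lambda$ there is nothing to prove.
\end{proof}

\end{document}
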